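# Well-posedness of the 3D Euler and Navier–Stokes equations by rough transport and Lie-transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Euler and Navier–Stokes equations on $\mathbb T^3$ with Kraichnan noise, acting either by transport or by Lie transport (SALT). Let $r>3$ and $\beta<1$, and let the Hölder exponent of the noise be small enough. Then for every viscosity $\nu\ge0$, including zero, every $L^r$ datum has a pathwise unique maximal solution. It becomes $C^\beta$ instantly, and for strong noise it is global with high probability, uniformly in $\nu$. In particular, a finite-mode SALT noise prevents blow-up, with high probability, for the Navier–Stokes equations with the ordinary Laplacian. We also prove the inviscid limit and, for transport noise, anomalous dissipation of energy for every nonzero datum.

## 1. Introduction

Goodair, Crisan and Lang [GCL] construct a unique maximal strong solution of the 3D Navier–Stokes equations with Holm's Lie-transport noise [Ho]. This matches the deterministic local theory. A central question of the field, at least since [FGP], is whether such noise gives a *better* theory: can it prevent blow-up, and can it restore uniqueness for Euler? We show that it can do both in three dimensions.

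### 1.1 Setting

Give $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ normalized Lebesgue measure. *Solenoidal* means divergence free with mean zero. The projection $P$ onto solenoidal fields has symbol $P_l=I-l\otimes l/|l|^2$, with $P_0=0$. For $\alpha>0$ put
$$\theta_k^2=\alpha|k|^{-3-2\alpha},\qquad k\in\mathbb Z^3\setminus\{0\}.$$
For each pair $\{k,-k\}$ and each vector $a$ of a fixed orthonormal basis of $k^\perp$, take the fields $\sqrt2\,\theta_ka\cos(k\cdot x)$ and $\sqrt2\,\theta_ka\sin(k\cdot x)$. Enumerate them as $\xi_m$, with wave vectors $k_m$. Let $W^m$ be independent Brownian motions on a filtered space satisfying the usual conditions. Then $\sum_m\xi_mW^m$ is the Kraichnan noise of spatial regularity $C^{\alpha-}$.

We treat two cases:
$$L_mu=P(\xi_m\cdot\nabla u)\quad\text{(transport)},\qquad L_mu=P\Big(\xi_m\cdot\nabla u+\sum_bu^b\nabla\xi_m^b\Big)\quad\text{(Lie)}.$$
The equation is
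$$du+P\operatorname{div}(u\otimes u)\,dt+\sqrt\kappa\sum_{|k_m|\le N}L_mu\circ dW^m=\nu\Delta u\,dt.$$
As usual, it is understood in Itô form:
$$du=\big[\nu\Delta u+\kappa S_Nu-P\operatorname{div}(u\otimes u)\big]dt-\sqrt\kappa\sum_{|k_m|\le N}L_mu\,dW^m,\qquad S_N=\tfrac12\sum_{|k_m|\le N}L_m^2. \tag{1}$$
The parameters $\kappa>0$, $\nu\ge0$, $1\le N\le\infty$ are **admissible** if
$$\kappa N^{-2\alpha}\le\nu .$$
This includes the full noise $N=\infty$ with any $\nu\ge0$. The Euler case is $(\nu,N)=(0,\infty)$. For $\nu>0$ it also includes noises with finitely many modes.

For $q\ge2$, an **$L^q$ solution** is a pair $(u,\tau)$, with $\tau>0$ a stopping time and $u$ a progressively measurable solenoidal process on $[0,\tau)$, such that almost surely:

- $u\in L^q((0,t)\times\mathbb T^3)$ for all $t<\tau$;
- each Fourier coefficient of $u$ is continuous and satisfies the integral form of (1) on $[0,\tau)$.

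Lemmas 4 and 5 show that all terms make sense. No differentiability or energy inequality is required, so every bounded adapted weak solution belongs to this class.

### 1.2 Previous results

*Blow-up.* Flandoli and Luo [FL], using Galeati's scaling limit [Ga], obtained global solutions with high probability for a noise that transports vorticity without stretching it. They left the Lie case open. Agresti [Ag] proved the corresponding result for transport noise on the velocity, at fixed positive viscosity. For Lie noise the best result is due to Agresti, Butori and Luongo [ABL]. It requires dissipation stronger than the Laplacian, for instance by a logarithm. They note that the energy conservation used in [Ag] is unavailable for Lie noise.

*Euler.* Deterministic bounded weak solutions are not unique [DS], for example for vortex sheet data [Sz]. Non-uniqueness persists under smooth transport noise [HLP]. With smooth Lie noise, local well-posedness is known for regular data [CFH]. Rough noise gives uniqueness for 2D Euler and other 2D active scalars [CM, BG, GLP]. In three dimensions, a gain of derivatives from rough noise was known in mean square for linear equations, namely for passive scalars [GGM] and passive vectors [BGM].

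*Dissipation.* Anomalous dissipation of enstrophy for 2D Euler with Kraichnan noise is proved in [GLP]. Total dissipation for Navier–Stokes advected by a specially constructed field is proved in [HPZZ].

### 1.3 Results

**Theorem 1.** Let $q>5$, $r>3q/5$ and $0<\beta<1$. There are $\alpha_0,c,C>0$, depending only on $(q,r,\beta)$, such that the following holds for $0<\alpha\le\alpha_0$, both types of noise, all admissible $(\kappa,\nu,N)$ and all solenoidal $u_0\in L^r$.

**(a) Existence and uniqueness.** There is an $L^q$ solution $(u,\tau^*)$ with datum $u_0$ such that every $L^q$ solution $(u',\tau')$ with this datum satisfies $\tau'\le\tau^*$ and $u'=u$ on $[0,\tau')$, almost surely. On $\{\tau^*<\infty\}$ we have $\|u\|_{L^q((0,\tau^*)\times\mathbb T^3)}=\infty$.

**(b) Regularization.** Almost surely $u\in C((0,\tau^*);C^\beta)$. If $N<\infty$, then $u\in C((0,\tau^*);C^\infty)$.

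**(c) Global existence.** There is an event $\Omega_0\subset\{\tau^*=\infty\}$ with
$$\mathbb P(\Omega_0)\ge1-C\Big(\frac{\|u_0\|_r}{\kappa}\Big)^{q/2},\qquad \mathbb E\Big[1_{\Omega_0}\sup_{t\ge1/\kappa}\big(e^{c\kappa t}\|u(t)\|_2\big)^{q/2}\Big]\le C\|u_0\|_r^{q/2}.$$
If $\beta<1-10/q$, then $\|u(t)\|_2$ can be replaced by $\|u(t)\|_{C^\beta}$.

**(d) Stability and inviscid limit.** Fix $\kappa$. Let $(u^n,\tau_n^*)$ be the maximal solutions for data $u_0^n\to u_0$ in $L^r$ and admissible $(\nu_n,N_n)$. Suppose that either $(\nu_n,N_n)=(\nu,N)$ for all $n$, or $\nu_n\to0$ and $(\nu,N)=(0,\infty)$. Then for all $T,\varepsilon>0$,
$$\mathbb P\Big(T<\tau^*,\text{ and either }\tau_n^*\le T\text{ or }\|u^n-u\|_{L^q((0,T)\times\mathbb T^3)}>\varepsilon\Big)\to0 .$$

Every $r>3$ is covered, by taking $q$ close to $5$. Parts (a), (b) and (d) hold for arbitrarily weak noise. For $\nu=0$ they make the 3D Euler equations well posed for all bounded data, including vortex sheets.

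The next result settles the Lie case left open in [FL, ABL], in the setting of [GCL].

**Theorem 2.** Let $\nu,M,\varepsilon>0$. There is a Lie-transport noise with finitely many smooth modes such that, for every solenoidal $u_0$ with $\|u_0\|_{H^1}\le M$, the maximal strong solution of the 3D SALT Navier–Stokes equations with viscosity $\nu$ is global, and smooth in space for $t>0$, with probability at least $1-\varepsilon$. One can take $\alpha$ and $C$ absolute, $\kappa=CM\varepsilon^{-1/3}$, and any finite $N\ge\max\{1,(\kappa/\nu)^{1/(2\alpha)}\}$.

The last result is the "zeroth law" of turbulence for this model.

**Theorem 3.** In Theorem 1 take transport noise and $\beta>3/4$, decreasing $\alpha_0$ if necessary. Fix any $\kappa>0$ and $u_0\ne0$. Let $(u,\tau^*)$ be the Euler solution, and let $(u^\nu,\tau^*_\nu)$ be the solution with viscosity $\nu>0$ and any admissible $N$.

(a) $\|u^\nu(t)\|_2^2+2\nu\int_0^t\|\nabla u^\nu\|_2^2=\|u_0\|_2^2$ for $t<\tau_\nu^*$.

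(b) Almost surely, on every interval $[s,t]\subset(0,\tau^*)$ with $s<t$ on which $u\not\equiv0$, we have $\|u(t)\|_2<\|u(s)\|_2$ and $u\notin L^2(s,t;H^{1-\alpha})$.

(c) For every $t>0$, in probability on the event $\{t<\tau^*\}$,
$$\lim_{\nu\to0}\,2\nu\int_0^{t\wedge\tau^*_\nu}\|\nabla u^\nu\|_2^2=\|u_0\|_2^2-\|u(t)\|_2^2>0 .$$

To my knowledge these are the first results on regularization of 3D Euler by transport noise, and the first on suppression of blow-up by Lie noise without hyperviscosity. The threshold $\alpha_0$ is small and is not computed. Theorem 3(b) shows that it must tend to $0$ as $\beta\to1$. Global existence is obtained with high probability, not almost surely.

### 1.4 Method

For small $\alpha$, the variance of the noise is spread over about $1/\alpha$ octaves. At frequency $\lambda$, all the finer octaves together produce an eddy viscosity of order $\kappa\lambda^{-2\alpha}$. The harmful terms, stretching included, decay geometrically away from the octave of $\lambda$, so they carry an extra factor $\alpha$.

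This gives the linear equation the maximal $L^p$ regularity of $\partial_t+(-\Delta)^{1-\alpha}$ (Proposition 6), without using any conservation law. Since $2-2\alpha>1$, the Euler nonlinearity is then of lower order.

Using the roughness exponent as a small parameter goes back to [GK] in physics. Diffusivity is built up scale by scale in [AV, ABK]. Maximal $L^p$ regularity was brought to the blow-up problem by Agresti; see [Ag]. Our fixed point follows [FJR], with a cut-off as in [BD].

## 2. The noise at one frequency

Writing $u(t)=\kappa\tilde u(\kappa t)$ and rescaling the Brownian motions replaces $(\kappa,\nu,u_0)$ by $(1,\nu/\kappa,u_0/\kappa)$. So from now on
$$\kappa=1,\qquad N^{-2\alpha}\le\nu,\qquad 0<\alpha\le\tfrac1{10},\qquad\gamma=2-2\alpha,\qquad A=\nu\Delta+S_N .$$
Unless stated otherwise, **constants do not depend on $\alpha,\nu,N$ or the frequency.** Throughout, $2\le p<\infty$.

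Fix a smooth radial $\psi$, equal to $1$ on $|\zeta|\le1$ and to $0$ on $|\zeta|\ge2$. For $j\ge0$ let $\Delta_j$ have symbol $\psi(2^{-j}l)-\psi(2^{1-j}l)$. Write $v_j=\Delta_jv$ and $\lambda=2^j$, so that $v_j$ has spectrum in $\lambda/2\le|l|\le2\lambda$. Set
$$\|v\|_{B^s_p}^p=\sum_j2^{jsp}\|v_j\|_p^p .$$
For a sequence $g=(g_m)$ of fields, put $\|g\|_p=\|(\sum_m|g_m|^2)^{1/2}\|_p$ and define $\|g\|_{B_p^s}$ accordingly. Minkowski's inequality gives $\|g\|_p^2\le\sum_m\|g_m\|_p^2$.

We use Bernstein's inequalities and the $L^p$ boundedness of $P$. We also use that a symbol supported in $|\zeta|\le4\lambda$, whose derivatives of order $n\le4$ are bounded by $B\lambda^{-n}$, has $L^p$ multiplier norm at most $CB$.

A shell $|k|\asymp R$ contributes $\asymp\alpha R^{-2\alpha}$ to $\sum\theta_k^2$. Summing over dyadic shells gives, for $R\ge1/4$,
$$cR^{-2\alpha}\le\sum_{|k|>R}\theta_k^2\le CR^{-2\alpha}, \tag{2}$$
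$$\sum_k\theta_k^2\min\Big\{\frac{|k|}R,\frac R{|k|}\Big\}\le C\alpha R^{-2\alpha}. \tag{3}$$
The proof rests on the factor $\alpha$ that is present in (3) and absent in (2).

If $h$ is smooth with mean zero on the unit sphere, then also
$$\Big|\sum_{R<|k|\le N}\theta_k^2\,h(k/|k|)\Big|\le C_h\,\alpha R^{-2\alpha}. \tag{4}$$
Indeed, the corresponding integral over a shell vanishes. For $R\ge4$, comparing each term with the integral over its unit cube costs $O(\alpha|k|^{-4-2\alpha})$, and the cubes meeting the boundary cost $O(\alpha R^{-1-2\alpha})$. The terms with $|k|\le4$ contribute $O(\alpha)$.

Given $j$, call a wave vector $k$, or an index $m$ with $k_m=k$, *low* if $|k|\le\lambda/4$ and *high* otherwise. By the symmetries of the lattice, $\sum\theta_k^2P_k=\frac23(\sum\theta_k^2)I$ over any spherical shell. Hence
$$\tfrac12\sum_{m\text{ low},\,|k_m|\le N}\xi_m(x)\otimes\xi_m(x)=D_jI,\qquad D_j=\tfrac13\sum_{k\text{ low},\,|k|\le N}\theta_k^2 . \tag{5}$$

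**Lemma 4 (eddy viscosity).** On solenoidal fields, $S_N$ is the Fourier multiplier $-\frac12\sum_{|k|\le N}\theta_k^2T_k(l)$, where
$$T_k(l)=|P_kl|^2P_lP_{k+l}\quad\text{(transport)},\qquad T_k(l)=|P_kl|^2I\quad\text{(Lie)}.$$
We have $\|T_kv_j\|_p\le C\lambda^2\|v_j\|_p$. Moreover, there are numbers $\nu_j\ge c\lambda^{-2\alpha}$ such that
$$\|Av_j-(D_j+\nu_j)\Delta v_j\|_p\le C\alpha\lambda^\gamma\|v_j\|_p . \tag{6}$$

*Proof.* Let $e_l=e^{il\cdot x}$, and let $L_{k,a}$ be the noise operator of the complex field $ae_k$. Adding the cosine and sine modes gives
$$S_N=\tfrac12\sum_{|k|\le N}\theta_k^2\sum_aL_{-k,a}L_{k,a}.$$
In the transport case, $a\perp k$ gives $L_{-k,a}L_{k,a}(be_l)=-(a\cdot l)^2P_lP_{k+l}b\,e_l$.

In the Lie case, the unprojected operator maps gradients and constants to gradients, so the inner projection can be dropped. The unprojected operator of $ae_k$ sends $be_l$ to $i[(a\cdot l)b+(a\cdot b)k]e_{k+l}$. That of $ae_{-k}$ sends this to $-(a\cdot l)^2be_l$.

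Since $\sum_a(a\cdot l)^2=|P_kl|^2$, the formula for $S_N$ follows. The bound on $T_k$ holds because the multiplier $P_{k+l}$ is $P$ conjugated by $e_k$.

Put
$$\nu_j=\nu+c_*\sum_{\lambda/4<|k|\le N}\theta_k^2,$$
with $c_*=\frac13$ in the Lie case and $c_*=\frac15$ in the transport case. By (2) and admissibility,
$$c\lambda^{-2\alpha}\le\sum_{\lambda/4<|k|\le N}\theta_k^2+CN^{-2\alpha}\le C\nu_j .$$
In the Lie case the left side of (6) is zero.

In the transport case, let $T_k^0(l)=|P_kl|^2P_l$ for low $k$ and $T_k^0(l)=|P_kl|^2P_lP_k$ for high $k$. We claim that
$$\|(T_k-T_k^0)v_j\|_p\le C\lambda^2\min\{|k|/\lambda,\ \lambda/|k|\}\,\|v_j\|_p .$$
For $\lambda/8<|k|<8\lambda$, bound the two operators separately. For other $k$, use the multiplier bound with a cut-off to $\lambda/4\le|\zeta|\le4\lambda$, where
$$|\nabla^n(P_{\zeta+k}-P_\zeta)|\le C\frac{|k|}\lambda\lambda^{-n}\ \ (|k|\le\lambda/8),\qquad |\nabla^n(P_{\zeta+k}-P_k)|\le C\frac\lambda{|k|}\lambda^{-n}\ \ (|k|\ge8\lambda).$$
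This proves the claim. By (3), replacing $T_k$ by $T_k^0$ causes an error allowed in (6).

The low modes now give exactly $D_j\Delta v_j$. In the high modes, (4) lets us replace the products of entries of $P_k$ by their spherical means, again with an allowed error. For $b\perp l$, the mean over unit vectors $n$ is
$$\operatorname{mean}_n\,|P_nl|^2P_nb=\big(1-\tfrac13-\tfrac13+\tfrac1{15}\big)|l|^2b=\tfrac25|l|^2b . \tag{7}$$
This gives $c_*=\frac15$ and proves (6). ∎

Define $\omega_n=2^{-n}$ for $n\ge0$ and $\omega_n=2^{n/2}$ for $n<0$. For solenoidal $v\in L^p$ put
$$z_j=\sum_{i\ge0}\omega_{j-i}\|v_i\|_p,\qquad G_m=\Delta_jL_mv-1_{\{m\text{ low}\}}\,\xi_m\cdot\nabla v_j .$$

**Lemma 5 (the remaining noise is small).** We have
$$\|G_m\|_p\le C\theta_{k_m}|k_m|\,z_j\quad(m\text{ low}),\qquad \|(G_m)_m\|_p\le C\sqrt\alpha\,\lambda^{\gamma/2}z_j . \tag{8}$$
For every $R\ge1/2$,
$$\|(\Delta_jL_mv)_{|k_m|>R}\|_p\le CR^{-\alpha}\lambda\|v\|_p . \tag{9}$$

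*Proof.* The convolution kernel $\Psi_j$ of $\Delta_jP$ satisfies
$$\|\Psi_j\|_1\le C,\qquad \int\operatorname{dist}(y,0)|\Psi_j(y)|\,dy\le C\lambda^{-1},\qquad\|\Psi_j\|_2\le C\lambda^{3/2}.$$

*Low modes.* By frequency support we may replace $v$ by $\tilde v=\sum_{|i-j|\le2}v_i$. In the transport case,
$$G_m(x)=\int\Psi_j(x-y)\big[(\xi_m(y)-\xi_m(x))\cdot\nabla\tilde v(y)\big]dy .$$
In the Lie case one adds $\Delta_jP\sum_b\tilde v^b\nabla\xi_m^b$. Both terms have $L^p$ norm at most $C\|\nabla\xi_m\|_\infty\|\tilde v\|_p$. This is the first bound in (8).

By (3), $\sum_{\rm low}\theta_k^2|k|^2\le C\alpha\lambda^\gamma$, so the low modes also satisfy the second bound. They satisfy (9) by (2), since $\|\Delta_jL_mv\|_p\le C\theta_{k_m}\lambda z_j$ and $z_j\le C\|v\|_p$.

*High modes.* Write $L_mv=P(\Gamma(v)\xi_m)$, where $\Gamma(v)^{ab}=\partial_bv^a$ in the transport case and $\Gamma(v)^{ab}=\partial_bv^a-\partial_av^b$ in the Lie case. The latter formula holds because $P\nabla(v\cdot\xi_m)=0$.

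Let $\mathcal M$ be any set of high modes on which $\theta_k\le B|k|^{-3/2}$. If $m$ is high and $\Delta_jL_mv_i\ne0$, then $|k_m|\ge2^{\max(i,j)}/16$. The fields $\xi_m/\theta_{k_m}$ are orthonormal in $L^2$. So Bessel's inequality gives, for each $x$,
$$\sum_{m\in\mathcal M}|\Delta_jL_mv_i(x)|^2\le CB^2\,2^{-3\max(i,j)}\int|\Psi_j(x-y)|^2|\nabla v_i(y)|^2dy .$$
By Young's convolution inequality in $L^{p/2}$,
$$\|(\Delta_jL_mv_i)_{m\in\mathcal M}\|_p\le CB\,2^{-\frac32\max(i,j)}\,2^{\frac32j}\,2^i\|v_i\|_p=CB\lambda\,\omega_{j-i}\|v_i\|_p .$$
Sum over $i$. Take $B=C\sqrt\alpha\,\lambda^{-\alpha}$ for (8) and $B=R^{-\alpha}$ for (9). ∎

## 3. Maximal regularity without viscosity

Consider the linear equation
$$dv=(Av+f)\,dt-\sum_{|k_m|\le N}L_mv\,dW^m+\sum_{|k_m|>N}g_m\,dW^m,\qquad v(0)=v^0, \tag{10}$$
with deterministic solenoidal $v^0$ and progressively measurable solenoidal $f,g$. Its $L^p$ solutions are defined as for (1). The term $g$ will only serve to compare different values of $N$.

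For a stopping time $\tau$ put
$$\|v\|^p_{\mathcal E_p^\sigma(\tau)}=\mathbb E\sum_j2^{j\sigma p}\Big(2^{-j\gamma}\sup_{t<\tau}\|v_j\|_p^p+\int_0^\tau\|v_j\|_p^p\,dt\Big),$$
and write $\mathcal E_p^\sigma=\mathcal E_p^\sigma(\infty)$. A solution with finite norm has paths in $C([0,\tau);B_p^{\sigma-\gamma/p})$. For $p\le s<\infty$,
$$\big(\mathbb E\|v\|^p_{L^s((0,\tau)\times\mathbb T^3)}\big)^{1/p}\le C\|v\|_{\mathcal E^\sigma_p(\tau)}\qquad\text{if }\sigma>\frac5p-\frac5s. \tag{11}$$
Indeed,
$$\|v_j\|_{L^s_{t,x}}\le C\lambda^{3/p-3/s}\|v_j\|_{L^\infty_tL^p_x}^{1-p/s}\|v_j\|_{L^p_{t,x}}^{p/s}.$$
The $L^p(\Omega)$ norm of the right side is at most $C\lambda^{(3+\gamma)(1/p-1/s)-\sigma}\|v\|_{\mathcal E_p^\sigma(\tau)}$, which is summable in $j$.

**Proposition 6.** Let $-\frac12<\sigma<1$, and let $\alpha$ be small in terms of $(p,\sigma)$. Every $L^p$ solution of (10) on $[0,\tau)$ satisfies
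$$\|v\|^p_{\mathcal E^\sigma_p(\tau)}\le C\|v^0\|^p_{B_p^{\sigma-\gamma/p}}+C\,\mathbb E\int_0^\tau\Big(\|f\|^p_{B_p^{\sigma-\gamma}}+\|g\|^p_{B_p^{\sigma-\gamma/2}}\Big)dt,$$
with $C=C(p,\sigma)$. In particular, $L^p$ solutions are unique.

*Proof.* Assume that the right side is finite. By stopping and monotone convergence, we may assume that $\tau$ and $\int_0^\tau\|v\|_p^p$ are bounded.

*Step 1: one block.* Fix $j$. The process $v_j$ is a finite-dimensional Itô process. Let $E=Av_j-(D_j+\nu_j)\Delta v_j$. Set $\tilde G_m=-G_m$ for $|k_m|\le N$ and $\tilde G_m=\Delta_jg_m$ otherwise. Let $\sum'$ denote the sum over low modes with $|k_m|\le N$. A Cartesian component $h=v_j^a$ satisfies
$$dh=\big[(D_j+\nu_j)\Delta h+E^a+f_j^a\big]dt-{\sum}'\xi_m\cdot\nabla h\,dW^m+\sum_m\tilde G_m^a\,dW^m .$$

Apply Itô's formula to $\int|h|^p$. By (5), the quadratic variation of the transport terms cancels the contribution of $D_j\Delta h$ exactly. Their martingale contribution vanishes because $\operatorname{div}\xi_m=0$. What remains is
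$$\begin{aligned}d\!\int|h|^p={}&-p(p-1)\nu_j\int|h|^{p-2}|\nabla h|^2\,dt+p\int|h|^{p-2}h\,(E^a+f_j^a)\,dt\\&+\tfrac{p(p-1)}2\int|h|^{p-2}\Big(\sum_m|\tilde G_m^a|^2-2{\sum}'(\xi_m\cdot\nabla h)\tilde G_m^a\Big)dt\\&+p\sum_m\Big(\int|h|^{p-2}h\,\tilde G_m^a\Big)dW^m .\end{aligned} \tag{12}$$

The first term is at most $-c\lambda^\gamma\|h\|_p^p\,dt$. This follows from $\nu_j\ge c\lambda^{-2\alpha}$ and the nonlinear Bernstein inequality of Danchin and Planchon:
$$\|h\|_p^p=-(p-1)\int|h|^{p-2}\nabla h\cdot\nabla\Delta^{-1}h\le C\lambda^{-1}\|h\|_p^{p/2}\Big(\int|h|^{p-2}|\nabla h|^2\Big)^{1/2}.$$

By Hölder's inequality, (8) and (3), the cross term in (12) is bounded by
$$C\|v_j\|_p^{p-1}\lambda z_j\sum_{\rm low}\theta_k^2|k|\le C\alpha\lambda^\gamma\|v_j\|_p^{p-1}z_j .$$
Put
$$F_j=\lambda^{-\gamma}\|f_j\|_p+\lambda^{-\gamma/2}\|\Delta_jg\|_p,\qquad \Xi_j=\sqrt\alpha\,z_j+F_j .$$
By (6), (8) and $\|v_j\|_p\le z_j$,
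$$\|E+f_j\|_p\le C\lambda^\gamma\Xi_j,\qquad\|\tilde G\|_p\le C\lambda^{\gamma/2}\Xi_j .$$
Therefore $Y=\sum_a\int|v_j^a|^p\asymp\|v_j\|_p^p$ satisfies
$$dY\le\lambda^\gamma\big(-c\|v_j\|_p^p+C\|v_j\|_p^{p-1}\Xi_j+C\|v_j\|_p^{p-2}\Xi_j^2\big)dt+dM,$$
where $M$ is a local martingale with $d\langle M\rangle\le C\lambda^\gamma\|v_j\|_p^{2p-2}\Xi_j^2\,dt$.

Stop temporarily when $Y$ reaches a large level. The Burkholder–Davis–Gundy inequality gives
$$\mathbb E\sup|M|\le\tfrac14\mathbb E\sup Y+C\lambda^\gamma\,\mathbb E\int\|v_j\|_p^{p-2}\Xi_j^2\,dt .$$
Use Young's inequality, absorb, and remove the temporary stopping. We obtain
$$\lambda^{-\gamma}\,\mathbb E\sup_{t<\tau}\|v_j\|_p^p+\mathbb E\int_0^\tau\|v_j\|_p^p\le C\lambda^{-\gamma}\|\Delta_jv^0\|_p^p+C\,\mathbb E\int_0^\tau\Xi_j^p . \tag{13}$$

*Step 2: all blocks.* Let
$$y_j=\Big(\mathbb E\int_0^\tau\|v_j\|_p^p\Big)^{1/p},\qquad b_j=\lambda^{-\gamma/p}\|\Delta_jv^0\|_p+\Big(\mathbb E\int_0^\tau F_j^p\Big)^{1/p}.$$
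The sequence $y$ is bounded. By (13) and Minkowski's inequality,
$$y\le Cb+\mathcal Ty,\qquad(\mathcal Ty)_j=C\sqrt\alpha\sum_i\omega_{j-i}y_i .$$
Since $-\frac12<\sigma<1$, we have $\sum_n(1+2^{n\sigma})\omega_n<\infty$. So for small $\alpha$ the positive operator $\mathcal T$ has norm at most $\frac12$, both on $\ell^\infty$ and for the norm $\|(2^{j\sigma}y_j)\|_{\ell^p}$.

The first fact lets us iterate to get $y\le C\sum_{n\ge0}\mathcal T^nb$. The second then gives
$$\|(2^{j\sigma}y_j)\|_{\ell^p}\le C\|(2^{j\sigma}b_j)\|_{\ell^p}.$$
Multiplying (13) by $2^{j\sigma p}$ and summing completes the proof. ∎

We recall the linear variational theory [LR, Theorems 4.2.4 and 4.2.5]. Let $V\subset H\subset V^*$ be a Gelfand triple of Hilbert spaces. Suppose that $A:V\to V^*$ and $(L_m):V\to\ell^2(H)$ are bounded, and that for some $c',C'>0$,
$$2\langle Av,v\rangle+\sum_{|k_m|\le N}\|L_mv\|_H^2\le-c'\|v\|_V^2+C'\|v\|_H^2 . \tag{14}$$
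Then for $g=0$, $v^0\in H$ and $f\in L^2(\Omega\times(0,T);V^*)$, equation (10) has a solution in $C([0,T];H)\cap L^2(0,T;V)$. Also, Itô's formula for $\|v\|_H^2$ holds for any Itô process in $L^2_tV$ with drift in $L^2_tV^*$ and diffusion in $L^2_t\ell^2(H)$.

If $N<\infty$, and hence $\nu>0$, this applies to the solenoidal spaces $H=H^n$, $V=H^{n+1}$ for every integer $n\ge0$. Indeed, the noise contributes $\sum\langle L_mv,(L_m+L_m^*)v\rangle_{H^n}$ to (14), where the adjoint is taken in $H^n$. By the Leibniz rule and $\operatorname{div}\xi_m=0$, the operator $L_m+L_m^*$ is bounded on $H^n$. Here $c',C'$ depend on the parameters, but we only use this result qualitatively.

**Proposition 7.** Let $0<\sigma'<\sigma<1$, and let $\alpha$ be small in terms of $(p,\sigma)$. Suppose that $g=0$ and
$$\mathcal D=\|v^0\|_{B_p^{\sigma-\gamma/p}}+\|f\|_{L^p(\Omega\times\mathbb R_+;B_p^{\sigma-\gamma})}<\infty .$$
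Then (10) has a solution $v\in\mathcal E_p^\sigma$. If $v'$ is the solution with the same data and admissible parameters $(\nu',N')$, where $N'\ge N$, then
$$\|v-v'\|_{\mathcal E_p^{\sigma'}}\le C\big(|\nu-\nu'|+N^{-\alpha}\big)^\vartheta\,\mathcal D,\qquad\vartheta=\frac{\sigma-\sigma'}{\sigma+1/4}. \tag{15}$$

*Proof.* Suppose first that both solutions exist, and put $d=|\nu-\nu'|+N^{-\alpha}$. The difference $v-v'$ solves (10) with zero datum, forcing $\tilde f=(A-A')v'$, and $g_m=L_mv'$ for $N<|k_m|\le N'$. Lemma 4, (2) and (9) give
$$\|\Delta_j\tilde f\|_p\le Cd\lambda^2\|v'\|_p,\qquad\|\Delta_jg\|_p\le Cd\lambda\|v'\|_p .$$
Since $2\alpha\le\frac15<\frac14$, Proposition 6 with exponent $-\frac14$ yields
$$\|v-v'\|_{\mathcal E_p^{-1/4}}\le Cd\,\|v'\|_{L^p(\Omega\times\mathbb R_+\times\mathbb T^3)}\le Cd\,\mathcal D .$$
Also $\|v-v'\|_{\mathcal E^\sigma_p}\le C\mathcal D$. Hölder's inequality in $j$ gives (15).

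For existence when $N<\infty$, truncate the data to the blocks $j\le n$ and use the variational theory with $H=H^2\subset L^p$. By Proposition 6, these solutions are Cauchy in $\mathcal E_p^\sigma$.

For $N=\infty$, take the solutions with parameters $(\nu+n^{-2\alpha},n)$. By (15), they are Cauchy in $\mathcal E_p^{\sigma'}$.

In both cases they converge in $L^2(\Omega\times(0,T)\times\mathbb T^3)$ for each $T$. Lemma 4, and (9) with $p=2$, let us pass to the limit in each Fourier coefficient of the equation. The limit lies in $\mathcal E_p^\sigma$ by Proposition 6. ∎

## 4. Proof of Theorems 1 and 2

We may assume $r\le q$. Set $p=q/2$ and $\sigma_0=\frac12(5/q-3/r)>0$. Fix $\sigma$ with $\max\{5/q,\beta\}<\sigma<1$. If $\beta+10/q<1$, require also $\sigma>\beta+10/q$.

We take $\alpha\le\min\{\sigma_0,(1-\sigma)/4\}$. We use Propositions 6 and 7 only for finitely many exponents, determined by $(q,r,\beta)$, and this fixes $\alpha_0$. Bernstein's inequalities give
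$$\|u_0\|_{B_q^{\sigma_0-\gamma/q}}\le C\|u_0\|_r,\qquad \|F\|_{B_s^{\sigma-\gamma}}+\|P\operatorname{div}F\|_{B_s^{\sigma-\gamma}}\le C\|F\|_s\quad(2\le s<\infty). \tag{16}$$

Write $Z(a,b)=L^q((a,b)\times\mathbb T^3)$. Let $\mathcal Z$ be the Banach space of progressively measurable solenoidal processes with norm $(\mathbb E\|u\|^p_{Z(0,\infty)})^{1/p}$. Write $\mathcal L=L^p(\Omega\times\mathbb R_+\times\mathbb T^3)$.

With $g=0$, let $\mathcal Hu_0$ solve (10) with datum $u_0$ and $f=0$. Let $\mathcal KF$ solve it with zero datum and $f=-P\operatorname{div}F$. Apply Section 3 in $\mathcal E_q^{\sigma_0}$ for $\mathcal H$ and in $\mathcal E_p^\sigma$ for $\mathcal K$. Since $5/p-5/q=5/q<\sigma$, (11) and (16) give a constant $K\ge1$ such that
$$\|\mathcal Hu_0\|_{\mathcal Z}\le K\|u_0\|_r,\qquad\|1_{(0,\rho)}\mathcal KF\|_{\mathcal Z}\le K\|1_{(0,\rho)}F\|_{\mathcal L} \tag{17}$$
for every stopping time $\rho$.

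Admissibility gives $N^{-\alpha}\le\sqrt\nu$. So by (15) and (11), as $\nu\to0$ the operators $\mathcal H:L^r\to\mathcal Z$ and $\mathcal K:\mathcal L\to\mathcal Z$ converge in operator norm to those for $(\nu,N)=(0,\infty)$.

If $u$ is an $L^q$ solution of (1) on $[0,\rho)$ and $\|u\|_{Z(0,\rho)}$ is bounded, linear uniqueness gives
$$u=\mathcal Hu_0+\mathcal K(1_{(0,\rho)}u\otimes u)\quad\text{on }[0,\rho). \tag{18}$$

Fix $\delta\le1/(16K)$, small enough also for Step 4 below.

**Step 1: existence.** Let $\chi(x)=\min\{1,(2-x)_+\}$. For a stopping time $\rho$ define
$$\Phi_\rho(U)=\chi_U\,U\otimes U,\qquad\chi_U(t)=1_{\{t>\rho\}}\,\chi\big(\|U\|_{Z(\rho,t)}/\delta\big).$$
We claim that
$$\|\Phi_\rho(U)-\Phi_\rho(V)\|_{\mathcal L}\le8\delta\|U-V\|_{\mathcal Z}. \tag{19}$$
Fix a sample point. Let $t_U,t_V$ be the times at which the respective $Z(\rho,\cdot)$ norms reach $2\delta$, and suppose $t_U\le t_V$. Write the difference as
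$$\chi_U(U\otimes U-V\otimes V)+(\chi_U-\chi_V)V\otimes V.$$
The first term is supported in $(\rho,t_U)$ and the second in $(\rho,t_V)$. Each has $L^p_{t,x}$ norm at most $4\delta\|U-V\|_{Z(0,\infty)}$. This proves (19).

Put $\tau_0=0$. Suppose that $u$ has been constructed on $[0,\tau_n)$, with $\|u\|_{Z(0,\tau_n)}\le n\delta$. By (17) and (19), the equation
$$U=\mathcal Hu_0+\mathcal K\big(1_{(0,\tau_n)}u\otimes u+\Phi_{\tau_n}(U)\big) \tag{20}$$
has a unique solution in $\mathcal Z$, by contraction. By (17) and (18), $U=u$ on $[0,\tau_n)$. Define
$$\tau_{n+1}=\inf\{t>\tau_n:\|U\|_{Z(\tau_n,t)}\ge\delta\},$$
and extend $u$ by $U$ up to $\tau_{n+1}$. The cut-off is inactive there, so $u$ solves (1).

Let $\tau^*=\lim_n\tau_n\ge\tau_1>0$. If $\tau^*<\infty$, then $\|u\|^q_{Z(0,\tau_n)}=n\delta^q$ for every $n$. This is the blow-up criterion in (a).

**Step 2: uniqueness and stability.** Let $(u',\tau')$ be any $L^q$ solution, with datum $u_0'$ and possibly different admissible parameters. Let $\mathcal H',\mathcal K'$ be its operators, and put $w=u'-u$. Fix $n$ and set
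$$\rho=\sup\{t<\tau'\wedge\tau_n:\|w\|_{Z(0,t)}<\delta\},\qquad a_i=\|1_{(0,\rho\wedge\tau_i)}w\|_{\mathcal Z}\le\delta .$$
By (18), on $[0,\rho)$,
$$w=\big[\mathcal H'u_0'-\mathcal Hu_0+(\mathcal K'-\mathcal K)(1_{(0,\rho)}u\otimes u)\big]+\mathcal K'\big(1_{(0,\rho)}(u\otimes w+w\otimes u+w\otimes w)\big).$$
The bracket has $\mathcal Z$ norm at most
$$e=K\|u_0'-u_0\|_r+\|\mathcal H'-\mathcal H\|\,\|u_0\|_r+n^2\|\mathcal K'-\mathcal K\| .$$
Apply (17) up to $\rho\wedge\tau_i$, and split the time interval at $\tau_{i-1}$. For $1\le i\le n$ this gives
$$a_i\le e+K\delta(2na_{i-1}+3a_i).$$
Hence $a_i\le2e+na_{i-1}$. Since $a_0=0$, we get $a_n\le C_ne$.

If the data and parameters agree, then $e=0$. So $w=0$ on $[0,\rho)$, which forces $\rho=\tau'\wedge\tau_n$. Thus $u'=u$ on $[0,\tau'\wedge\tau^*)$, and the blow-up criterion gives $\tau'\le\tau^*$. This proves (a).

For (d), let $u'$ be maximal and let $\varepsilon\le\delta$. Suppose that $T<\tau_n$ and $\|w\|_{Z(0,\rho)}<\varepsilon$. Then $\rho=\tau'\wedge\tau_n$ and $\|u'\|_{Z(0,\rho)}<\infty$. The blow-up criterion for $u'$ gives $\tau'>T$, and so $\|w\|_{Z(0,T)}<\varepsilon$. The probability in (d) is therefore at most
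$$\mathbb P(\tau_n\le T<\tau^*)+(C_ne/\varepsilon)^p .$$
Along the sequences in (d), $e\to0$ for fixed $n$. Then let $n\to\infty$.

**Step 3: regularity.** Suppose that almost surely $u\in L^s_{\rm loc}((0,\tau^*);L^s)$ for some $s\ge q$. Let $\eta(t)$ be smooth and vanish near $0$. Then $\eta u$ solves (10) with zero datum and
$$f=\eta'u-\eta P\operatorname{div}(u\otimes u). \tag{21}$$
By (16), $f\in L^{s/2}(0,t;B^{\sigma-\gamma}_{s/2})$ for $t<\tau^*$. Stop when this norm reaches a large level. Proposition 6 shows that $\eta u\in\mathcal E^\sigma_{s/2}(\rho_n)$ for stopping times $\rho_n\uparrow\tau^*$.

By (11), $u\in L^{s'}_{\rm loc}((0,\tau^*);L^{s'})$ whenever $s\le s'<\infty$ and $5/s-5/s'<\sigma-5/q$. Starting from $s=q$, finitely many steps reach an $s$ with $\sigma-10/s>\beta$. For this $s$, $u$ is continuous on $(0,\tau^*)$ with values in $B_{s/2}^{\sigma-2\gamma/s}\subset C^\beta$.

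Now let $N<\infty$, and suppose that $u\in L^2_{\rm loc}((0,\tau^*);H^n)$. This holds for $n=0$. Since $\|u\otimes u\|_{H^n}\le C_n\|u\|_\infty\|u\|_{H^n}$, the forcing (21) is locally in $L^2_tH^{n-1}$.

After stopping, the variational theory gives a solution in $C_tH^n\cap L^2_tH^{n+1}$. It equals $\eta u$ by Proposition 6 with integrability exponent $2$. Induction on $n$ completes the proof of (b).

**Step 4: global existence.** Let $U$ solve (20) with $n=0$. By (17) and (19), $\|U\|_{\mathcal Z}\le2K\|u_0\|_r$. On the event
$$\Omega_0=\{\|U\|_{Z(0,\infty)}<\delta\}$$
we have $\tau_1=\infty$ and $u=U$. Markov's inequality gives $\mathbb P(\Omega_0^c)\le(2K\|u_0\|_r/\delta)^p$.

For the decay, let $\eta(t)=\min\{t,1\}e^{c_0t}$ with $0<c_0\le1$, and put $V=\eta U$. Then $V$ solves (10) with zero datum and forcing $\eta'U-P\operatorname{div}(\eta\Phi_0(U))$. We have
$$0\le\eta'\le3\cdot1_{(0,1)}+c_0\eta,\qquad\|\eta\Phi_0(U)\|_{L^p((0,T)\times\mathbb T^3)}\le2\delta\|V\|_{Z(0,T)} .$$
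By Proposition 6, (11) and (16), the norm $\|V\|_{\mathcal E_p^\sigma(T)}$ is finite for $T<\infty$, and
$$\|V\|_{\mathcal E_p^\sigma(T)}\le C_1\|U\|_{\mathcal Z}+C_1(c_0+\delta)\|V\|_{\mathcal E_p^\sigma(T)},$$
where $C_1$ is independent of $T,c_0,\delta$. Take $c_0,\delta\le1/(4C_1)$, absorb, and let $T\to\infty$. This gives
$$\mathbb E\sup_{t\ge1}e^{c_0pt}\|U(t)\|^p_{B_p^{\sigma-\gamma/p}}\le C\|u_0\|_r^p .$$
This Besov space embeds in $L^2$, and it embeds in $C^\beta$ when $\sigma>\beta+10/q$. Undoing the rescaling gives (c). Theorem 1 is proved. ∎

**Proof of Theorem 2.** Apply Theorem 1 with $q=r=6$, $\beta=\frac12$ and $\alpha=\alpha_0$. Since $H^1\subset L^6$, the stated choice of $\kappa$ and $N$ gives $\mathbb P(\tau^*=\infty)\ge1-\varepsilon$.

By [GCL, Theorem 5.4], rescaled to viscosity $\nu$, there is a unique maximal strong solution $\bar u$ with lifetime $\Theta>0$. It lies in $C([0,t];H^1)\cap L^2(0,t;H^2)$ for $t<\Theta$, and
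$$\sup_{t<\Theta}\|\bar u\|_{H^1}^2+\int_0^\Theta\|\bar u\|_{H^2}^2=\infty\quad\text{on }\{\Theta<\infty\}.$$
It is an $L^6$ solution, so $\Theta\le\tau^*$ and $\bar u=u$ on $[0,\Theta)$. If $\Theta<\tau^*$, then $u\in C([\Theta/2,\Theta];C^\infty)$ by Theorem 1(b), contradicting this criterion. Hence $\Theta=\tau^*$. ∎

## 5. Proof of Theorem 3

**(a)** In the transport case each $L_m$ is antisymmetric on solenoidal $L^2$ fields, and $\sum_m\|L_mv\|_2^2\le C\|\nabla v\|_2^2$. So with $H=L^2$ and $V=H^1$, the left side of (14) equals $-2\nu\|\nabla v\|_2^2$, even for $N=\infty$.

Up to each stopping time of Step 1, $P\operatorname{div}(u^\nu\otimes u^\nu)$ lies in $L^2(\Omega\times(0,T);H^{-1})$, because $q>4$. By linear uniqueness, $u^\nu$ coincides there with the variational solution. In Itô's formula for $\|u^\nu\|_2^2$, the martingale and the nonlinear term vanish. This gives (a).

**(b)** For $R\ge1$ put
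$$\phi(l)=(1+|l|^2/R^2)^{-1/2},\qquad\Lambda=R+|l|,$$
so that $R/\Lambda\le\phi(l)\le\sqrt2R/\Lambda$. Define
$$J(k,l)=\theta_k^2|P_kl|^2|P_{k+l}\hat u(l)|^2,$$
$$\Pi_R=\sum_{k,l}J(k,l)\big(\phi(l)-\phi(k+l)\big),\qquad Q_R=\sum_l\Lambda^{-2\alpha}\phi(l)|l|^2|\hat u(l)|^2 .$$
The quantity $\Pi_R$ is the energy flux through frequency $R$ caused by the noise. We claim that for small $\alpha$,
$$cQ_R\le\Pi_R\le CQ_R. \tag{22}$$
This follows from three estimates.

1. If $|k|\le\Lambda/2$, then $|\phi(k+l)-\phi(l)|\le C\phi(l)|k|/\Lambda$. By (3), these terms contribute at most $C\alpha Q_R$ in absolute value.

2. If $|k|>\Lambda/2$, the positive terms contribute at most $CQ_R$, by (2). A negative term has $|k+l|<|l|$. Since $\theta_k^2\le C\alpha\Lambda^{-3-2\alpha}$ and $\sum_{|l'|<|l|}\phi(l')\le C\Lambda^3\phi(l)$, the negative terms contribute at least $-C\alpha Q_R$.

3. If $|k|>5\Lambda$, then $\phi(l)-\phi(k+l)\ge\frac34\phi(l)$. Using $P_{k+l}=P_k+O(|l|/|k|)$ with (3), (4) and (7),
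$$\sum_{|k|>5\Lambda}J(k,l)=\Big(\tfrac25\sum_{|k|>5\Lambda}\theta_k^2+O(\alpha\Lambda^{-2\alpha})\Big)|l|^2|\hat u(l)|^2 .$$
By (2), these terms contribute at least $cQ_R$ for small $\alpha$.

The same estimates give $\sum_k\theta_k^2\phi(k+l)\le C\phi(l)$. Adding the cosine and sine modes gives
$$\sum_m|\widehat{L_mu}(l')|^2=\sum_{k+l=l'}J(k,l).$$
Taking $R=1$, we deduce
$$\sum_m\|L_mu\|^2_{H^{-1/2}}\le C\|u\|^2_{H^{1/2}}. \tag{23}$$

On $(0,\tau^*)$ the process $u$ is continuous in $C^\beta\subset H^{3/4}$, and its drift is locally bounded in $H^{-3/2}$. After localization, Itô's formula in the triple $H^{1/2}\subset H^{-1/2}\subset H^{-3/2}$ applies to the equivalent squared norm $X=\langle\phi(D)u,u\rangle$. Lemma 4 gives $2\langle\phi(D)u,S_\infty u\rangle=-\sum_{k,l}J(k,l)\phi(l)$. Therefore
$$dX=-\Pi_R\,dt-2\langle\phi(D)u,\operatorname{div}(u\otimes u)\rangle\,dt-2\sum_m\langle\phi(D)u,L_mu\rangle\,dW^m .$$

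Mollification shows that $\langle u,\operatorname{div}(u\otimes u)\rangle=\langle u,L_mu\rangle=0$, in the duality between $H^{1/2}$ and $H^{-1/2}$. So in the last two terms we may replace $\phi(D)u$ by $h=\phi(D)u-u$. Since $1-\phi(l)\le(|l|/R)^{1/4}$,
$$\|h\|_{H^{1/2}}\le R^{-1/4}\|u\|_{H^{3/4}} .$$
On compact subintervals of $(0,\tau^*)$, the nonlinear term and $X-\|u\|_2^2$ are thus $O(R^{-1/4})$ pathwise. By (23), the quadratic variation of the martingale is $O(R^{-1/2})$.

Fix rationals $0<s<t$. Since $2\alpha<\frac14$, on the event $\{t<\tau^*\}$ we obtain
$$\|u(s)\|_2^2-\|u(t)\|_2^2=\int_s^t\Pi_R+o(R^{-2\alpha}) \tag{24}$$
in probability as $R\to\infty$, and hence almost surely along a subsequence.

By (22), $R^{2\alpha}\Pi_R\ge c\sum_{|l|\le R}|\hat u(l)|^2$. If $u\not\equiv0$ on $[s,t]$, the right side of (24) is therefore positive for large $R$ in the subsequence. Hence $\|u(t)\|_2<\|u(s)\|_2$.

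If moreover $u\in L^2(s,t;H^{1-\alpha})$, then $\int_s^tQ_R\to0$ by dominated convergence. By (22) and (24), this contradicts the strict inequality just proved. Continuity extends both conclusions from rational intervals to all intervals.

**(c)** By Theorem 1(d), every sequence $\nu\to0$ has a subsequence along which the following holds almost surely: for every $T<\tau^*$, eventually $\tau^*_\nu>T$, and $u^\nu\to u$ in $L^2((0,T)\times\mathbb T^3)$.

By (a), the functions $\|u^\nu(\cdot)\|_2$ are nonincreasing and bounded by $\|u_0\|_2$. Their $L^2_{\rm loc}$ limit $\|u(\cdot)\|_2$ is continuous on $(0,\tau^*)$, so they converge pointwise there. Together with (a), this gives the limit in (c), and also $\|u(\cdot)\|_2\le\|u_0\|_2$.

If $u(t)=0$, the limit is $\|u_0\|_2^2>0$. Otherwise, (b) gives $\|u(t)\|_2<\|u(t/2)\|_2\le\|u_0\|_2$, and the limit is again positive. ∎
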